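\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Mh}{\widehat M}
\DeclareMathOperator{\AF}{AF}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}

\title{The $k$-dilation of maps between spheres and the Adams filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov and Guth asked which homotopy classes of maps $S^m\to S^n$ contain maps of arbitrarily small $k$-dilation. For $k\ge3$, an obstruction for torsion classes was known only when a Steenrod square detects the class, which forces $m-n\in\{1,3,7\}$. We prove an obstruction for every nonzero stable class. If the class has Adams filtration $j$ at the prime $p$ and $m$ is large, its $k$-dilation is bounded below for all $k\le (m+1)/p^j$. We also construct maps of small $k$-dilation. As a result, the threshold for the first $p$-torsion class is $k=m/p+O(1)$. In general, the threshold is a small fraction of $m$ exactly when the Adams filtration is large at all small primes.
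\end{abstract}

\maketitle

\section{Introduction}

The $k$-dilation of a Lipschitz map $f:S^m\to S^n$ between unit spheres is $\Dil_k f=\|\Lambda^kdf\|_{L^\infty}$. It measures how much $f$ stretches $k$-dimensional volumes. Gromov \cite[p.~231]{Gr} asked for which $k,q,m,n$ a map with small $\|\Lambda^kdf\|_{L^q}$ must be null-homotopic. Guth \cite{G1} found essential maps with arbitrarily small $3$-dilation, and raised the problem of deciding which classes contain maps of arbitrarily small $k$-dilation.

Throughout, $s=m-n\ge1$, and $\pi_s^\st$ is the stable $s$-stem. For $\alpha\in\pi_s^\st$ and $m\ge 2s+2$, put
\[
k_m(\alpha)=\min\Big\{k:\ \inf\{\Dil_kf : f:S^m\to S^{m-s}\text{ represents }\alpha\}=0\Big\}.
\]
The infimum also vanishes for all larger $k$, because of the pointwise inequality
\begin{equation}\label{eq:mono}
|\Lambda^cdf|\le|\Lambda^kdf|^{c/k}\qquad(c\ge k).
\end{equation}
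Our lower bounds hold for Lipschitz maps and our examples are smooth, so the choice of regularity does not matter below.

\subsection*{Previous results}
\begin{enumerate}
\item If $\alpha\ne0$, then $k_m(\alpha)\ge3$. This is due to Gromov \cite{Gr}. Tsui and Wang \cite{TW} showed that $\Dil_2f<1$ already makes $f$ null-homotopic.
\item If $\alpha$ is suspended from $\pi_{m_0}(S^{n_0})$, then $k_m(\alpha)\le\lfloor mn_0/m_0\rfloor+1$ (Guth \cite{G1}).
\item Always $k_m(\alpha)\le\lfloor(m+1)/2\rfloor+1$, with equality if a Steenrod square detects $\alpha$ (Guth \cite{G2}).
\end{enumerate}
The lower bound in (3) applies only in stems $1$, $3$ and $7$. To our knowledge, nothing beyond $k_m(\alpha)\ge3$ was known for any other stable class. This includes the nonzero class $\eta^2\in\pi_m(S^{m-2})$ and every class of odd order. See \cite{Ch} for a recent account of this gap.

\subsection*{New results}
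Let $\AF_p(\alpha)\ge1$ be the filtration of $\alpha$ in the mod $p$ Adams spectral sequence. It is finite exactly when the $p$-primary part of $\alpha$ is nonzero.

\begin{mainthm}\label{thm:A}
Let $\alpha\in\pi_s^\st$ have $\AF_p(\alpha)=j<\infty$, and put $r=p^j$. Suppose that
\begin{equation}\label{eq:hyp}
rk\le m+1\qquad\text{and}\qquad(r-1)(k+s)\le m .
\end{equation}
Then there is $c>0$ such that every Lipschitz map $f:S^m\to S^n$ with stable class $\alpha$ satisfies
\[
\|\Lambda^kdf\|_{L^{rn/k}}\ge c .
\]
In particular, $k_m(\alpha)>(m+1)/p^j$ whenever $m\ge p^{2j}s$.
\end{mainthm}

The case $r=2$ recovers Guth's lower bound, with its sharp range of $k$.

\begin{mainthm}\label{thm:B}
Let $r\ge2$ be an integer. Suppose that $\alpha\in\pi_s^\st$ satisfies $\AF_p(\alpha)\ge3r-5$ for every prime $p<r$. Then
\[
k_m(\alpha)\le\Big\lceil\frac{m-1}{r}\Big\rceil+s+2\qquad\text{for all }m\ge2s+2 .
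\]
\end{mainthm}

The first consequence answers Gromov's question for every $k$ and every codimension, once the dimension is large.

\begin{cor}\label{cor:1}
If $m\ge2^{(s+3)/2}(k+s)$, then every map $S^m\to S^{m-s}$ of sufficiently small $k$-dilation is null-homotopic.
\end{cor}

The second is the odd-primary counterpart of the main theorem of \cite{G2}, up to an additive constant. The previous bounds were $3\le k_m(\alpha_1)\le 3m/(2p)+1$.

\begin{cor}\label{cor:2}
Let $p$ be an odd prime, and let $\alpha_1\in\pi^\st_{2p-3}$ have order $p$. For $m\ge p^2(2p-3)$,
\[
\frac{m+1}{p}<k_m(\alpha_1)\le\Big\lceil\frac{m-1}{p}\Big\rceil+2p-1 .
\]
\end{cor}

The third says that the Adams filtration controls the threshold from both sides.

\begin{cor}\label{cor:3}
For every $\alpha\ne0$, the threshold $k_m(\alpha)$ grows linearly in $m$. If $\alpha$ has $p$-power order and $\AF_p(\alpha)=j$, then
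\[
\frac1{p^{j}}\le\liminf_{m\to\infty}\frac{k_m(\alpha)}m\le\limsup_{m\to\infty}\frac{k_m(\alpha)}m\le\min\Big\{\frac1p,\frac3{j+3}\Big\}.
\]
For any sequence of classes $\beta_i$ in positive stems, $\limsup_m k_m(\beta_i)/m\to0$ if and only if $\AF_p(\beta_i)\to\infty$ for every prime $p$.
\end{cor}

We do not determine the exact slope when $j\ge2$. For $\eta^2$ our bounds are $1/4$ and $1/2$. We also say nothing about stably trivial classes.

Section \ref{sec:rank} adds a short result on maps whose derivative has low rank. It shows that $\alpha_1$ requires rank at least $\lfloor n/2\rfloor$. Thus small $k$-dilation and zero $k$-dilation have very different thresholds.

\subsection*{Method and credits}
For Theorem \ref{thm:A} we record the Cartesian powers $f,f^2,\dots,f^r$ at the chain level, together with their behavior along the diagonals. Section \ref{sec:inv} shows that this invariant detects $\alpha$. Section \ref{sec:geo} shows that it is determined by intersections with products of independent random polytopes, each of codimension at least $k$. If $f$ has small $k$-dilation, these intersections are usually empty.

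The use of Cartesian powers comes from \cite{G2}. Our complex is a chain version of Arone's model for mapping spaces \cite{Ar,P1}. Podkorytov \cite{P2} used filtrations of group algebras to show that finite-degree invariants separate homotopy classes. Complexes of transverse chains appear in \cite{Mc}. The main new step is Proposition \ref{prop:split}.

For Theorem \ref{thm:B} we evaluate the Goodwillie tower of the identity on finite sets. This yields a representative of $\alpha$ on a very thin box, with bounded derivative except where it maps into a low-dimensional set. We then fold the box into the sphere, as in \cite{G1}.

\section{Facts about the Adams filtration}

We use three known facts.

\smallskip
\textbf{(F1)} Let $Y$ be a reduced simplicial set modelling $S^n$. Let $GY$ be its Kan loop group, and let $\gamma_iGY$ be the mod $p$ (restricted) lower central series. \emph{If a class in $\pi_mY=\pi_{m-1}GY$ vanishes in $\pi_{m-1}(GY/\gamma_{p^j+1}GY)$, then its stable class has $\AF_p\ge j+1$.}

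This follows from the theorem of Bousfield, Curtis, Kan, Quillen, Rector and Schlesinger \cite{6A}. Stably, $\gamma_i/\gamma_{i+1}$ is contractible unless $i$ is a power of $p$, and the spectral sequence of the filtration by the $\gamma_{p^j}$ is the Adams spectral sequence from $E^2$ on.

\smallskip
\textbf{(F2)} \emph{If $\AF_p(\alpha)=j<\infty$, then $(2p-2)j\le s+3$.} This is the vanishing line of Adams and Liulevicius \cite[Theorem 3.4.5]{Ra}.

\smallskip
\textbf{(F3)} Let $\bS$ be the sphere spectrum. \emph{Suppose that a spectrum $C$ has, $p$-locally, a filtration with $e$ quotients, each an $H\Z$-module. Then every map $\bS\to C$ kills, $p$-locally, each $\alpha\in\pi_s^\st$ with $\AF_p(\alpha)\ge e$.}

This is formal for the $H\Z$-based Adams filtration, which agrees $p$-locally with $\AF_p$ in positive stems. To recall why, let $\bar\bS$ be the fiber of $\bS\to H\Z$. Then $H\Z\wedge\bar\bS$ is $p$-locally a wedge of shifts of $H\F_p$, so the smash powers of $\bar\bS$ form a mod $p$ Adams resolution of $\bar\bS$. The map $\bar\bS\to\bS$ identifies the Adams spectral sequences in positive stems, with a shift of filtration by one, because that of $H\Z$ lies in stem $0$.

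\begin{proof}[Proof of the corollaries]
Let $\alpha\ne0$, and choose $p$ with $j=\AF_p(\alpha)$ finite. By (F2), $p^j\le2^{(p-1)j}\le2^{(s+3)/2}$. So the hypothesis of Corollary \ref{cor:1} implies \eqref{eq:hyp}. It also implies $m\ge2s+2$. Since $\pi_s^\st$ is finite, Corollary \ref{cor:1} follows from Theorem \ref{thm:A}.

If $\alpha$ has $p$-power order, Theorem \ref{thm:B} applies with $r=p$ and with $r=\lfloor(j+5)/3\rfloor$. Together with Theorem \ref{thm:A}, this gives the inequalities in Corollary \ref{cor:3}. It also gives Corollary \ref{cor:2}, since $\AF_p(\alpha_1)=1$. The other assertions of Corollary \ref{cor:3} follow directly from the two theorems.
\end{proof}

\section{An invariant of order $r$}\label{sec:inv}

Fix $p$ and $r\ge2$. In this section and the next, all chains have coefficients in $\F=\F_p$.

\subsection{Configurations}
A \emph{configuration of dimension $t$} is a set $I$ of at most $r$ subsets of $\{1,\dots,t\}$, each with $m$ elements, whose union is $\{1,\dots,t\}$. We allow $I=\emptyset$, with $t=0$. A morphism $I\to I'$ is a monotone surjection $\{1,\dots,t\}\to\{1,\dots,t'\}$ that carries the set $I$ onto the set $I'$. In particular, it is injective on each member of $I$.

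This defines a finite category $\mathcal C$ in which every non-identity morphism lowers the dimension. A subset of a configuration is again a configuration, after renumbering its union. For $I\ne\emptyset$,
\begin{equation}\label{eq:dim}
m\le\dim I\le m|I|,\qquad\text{and}\qquad\dim I\ge m+1\ \text{ if }|I|\ge2 .
\end{equation}

A \emph{system} is a contravariant functor $F$ from $\mathcal C$ to chain complexes. For $0<i<\dim I$, merging $i$ and $i+1$ gives a morphism $d_i:I\to d_iI$, unless some member of $I$ contains both. Define a chain complex
\[
T(F)=\bigoplus_{I\ne\emptyset}F(I)[-\dim I],\qquad
(Dc)_I=\partial c_I-(-1)^{\deg c}\sum_i(-1)^id_i^*c_{d_iI},
\]
where undefined terms are omitted. The functor $T$ preserves quasi-isomorphisms.

Here is the meaning of these definitions. Let $X=\Delta[m]/\partial\Delta[m]$, and let $X_t^\circ$ be its set of $t$-simplices other than the base point. An element of $X_t^\circ$ is a monotone surjection $[t]\to[m]$, which we identify with its set of $m$ jumps. The configurations of dimension $t$ are then the subsets of $X_t^\circ$ of size at most $r$ that have no common degeneracy. The $d_i$ are the face maps, omitted when some member goes to the base point.

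For a reduced simplicial set $Y$, let $M(I)$ be the reduced normalized chain complex of the smash power $Y^{\wedge I}$, with $M(\emptyset)=\F$. Diagonal maps make $M$ a system. A simplicial map $f:X\to Y$ gives a $0$-cycle
\[
\phi(f)\in T(M),\qquad\phi(f)_I=\big(f(x)\big)_{x\in I}.
\]

\begin{prop}\label{prop:detect}
If $\phi(f)$ is a boundary in $T(M)$, then the class of $f$ vanishes in $\pi_{m-1}(GY/\gamma_{r+1}GY)$.
\end{prop}

\subsection{A vanishing lemma}
For a cosimplicial simplicial vector space $U^t_u$, let $\Tot U$ be the total complex of its normalization, graded by $u-t$. The following lemma is a form of Illusie's extension of derived functors to nonconnective complexes \cite{Il}. The vector spaces in it may carry an auxiliary weight grading.

\begin{lemma}\label{lem:cocon}
Let $V$ be a simplicial vector space with $\pi_iV=0$ for $i>m$, and put $U^t_u=(V_u)^{X_t^\circ}$. Let $\Phi$ be a functor that is a natural quotient of a tensor power of degree at most $r$. Then $H_i\Tot\Phi(U)=0$ for $i>0$.
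\end{lemma}

\begin{proof}
By the Dold--Kan correspondence, a cosimplicial simplicial vector space is the same as a double complex. If that double complex lies in the columns $t\le m$, then after applying $\Phi$ it lies in the columns $t\le rm$. Every functor preserves simplicial and cosimplicial homotopy equivalences. So a map of such double complexes that is a quasi-isomorphism on every row, or on every column, induces a quasi-isomorphism on $\Tot\Phi$.

The double complex of $U$ is the normalized complex of $V$, placed in column $m$. Replace it by its homology. This is a sum of pieces, each in a single bidegree $(t,u)$ with $u\le t$.

Consider one piece $L$ with $u\ge1$. Take copies of $L$ in bidegrees $(t,u)$, $(t-1,u-1)$ and $(t,u-1)$, with identity differentials from the first two to the third. This double complex projects to its first copy by a quasi-isomorphism on rows. It projects to its second copy by a quasi-isomorphism on columns. Hence, keeping the other pieces fixed, we may move $L$ to $(t-1,u-1)$ without changing $H_*\Tot\Phi$.

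After finitely many moves every piece has $u=0$. The object is then constant in the simplicial direction, so $\Tot\Phi$ lies in degrees $\le0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:detect}}
Let $G$ be the Postnikov quotient of $GY/\gamma_{r+1}GY$ that has the same $\pi_{m-1}$ and has trivial Moore complex in degrees $\ge m$. Explicitly, divide by the simplices all of whose $(m-1)$-dimensional faces, degenerate or not, are Moore boundaries. Let $G^w$ be the image of $\gamma_w$ in $G$.

The Moore complex is an exact functor. So the Moore complex of $\gr G=\bigoplus_wG^w/G^{w+1}$ also vanishes in degrees $\ge m$. Form the classifying complexes $W=\overline WG$ and $V=\overline W(\gr G)$. Then $V$ is a weight-graded simplicial vector space whose normalized complex vanishes above degree $m$.

The composite $X\to Y\to W$ is given by a Moore cycle $g\in G_{m-1}$. Suppose that $g\ne1$, and choose $w\le r$ with $g\in G^w\setminus G^{w+1}$. Then $g$ gives a nonzero class $\bar g\in\pi_mV^{(w)}$, where $V^{(w)}$ is the part of weight $w$. We show that $\phi(f)$ is not a boundary.

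\emph{Step 1: a filtered group algebra.}
The set $H=(W_u)^{X_t^\circ}$ is a product of groups $G_i$, and so is a filtered group. Let $\mathfrak m^v\subset\F[H]$ be spanned by the products $(h_1-1)\cdots(h_l-1)$ with $h_i\in H^{w_i}$ and $\sum w_i\ge v$. By the theorem of Jennings and Lazard \cite{La}, the map $\bar h\mapsto h-1$ identifies the restricted enveloping algebra of $\gr H$ with $\gr\F[H]$. (The map is onto, both sides have dimension $|H|$ if $H$ is finite, and $H$ is locally finite.)

Filter this enveloping algebra by word length. By the Poincar\'e--Birkhoff--Witt theorem, the associated graded is the symmetric algebra, modulo $p$-th powers, on
\[
\gr H=(V_u)^{X_t^\circ}=U_u^t .
\]
Every simplicial or cosimplicial operator is a composite of filtered homomorphisms and maps that multiply two factors of a product. Both kinds of map preserve both filtrations. On the symmetric algebras they induce the maps coming from the operators of $U$.

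Thus $\mathcal A=\mathfrak m^1/\mathfrak m^{w+1}$ is a cosimplicial simplicial vector space with a finite filtration whose quotients have the form $\Phi(U)$ of Lemma \ref{lem:cocon}. The smallest term of this filtration is $U^{(w)}$. By the lemma, $H_1\Tot(\mathcal A/U^{(w)})=0$. Therefore
\begin{equation}\label{eq:inj}
\pi_mV^{(w)}=H_0\Tot U^{(w)}\longrightarrow H_0\Tot\mathcal A\quad\text{is injective.}
\end{equation}

\emph{Step 2: comparison with $T(M)$.}
Write $\widetilde\F[\,\cdot\,]$ for the reduced free vector space on a pointed set. There is a cosimplicial simplicial isomorphism
\[
\ker\Big(\F\big[(Y_u)^{X_t^\circ}\big]\to\F\Big)\cong\bigoplus_{\emptyset\ne I\subset X_t^\circ}\widetilde\F\big[Y_u^{\wedge I}\big],\qquad y-*\longmapsto(y|_I)_I .
\]
Its inverse sends $(y_x)_{x\in I}$ to $\bigotimes_{x\in I}(y_x-*)\otimes\bigotimes_{x\notin I}*$. Hence $Y\to W$ sends the summand indexed by $I$ into $\mathfrak m^{|I|}$. So the induced map to $\mathcal A$ factors through the quotient by the summands with $|I|>r$. The total complex of that quotient is $T(M)$.

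We obtain a chain map $T(M)\to\Tot\mathcal A$. It sends $\phi(f)$ to $(f_t-1)_t$, where $f_t\in(W_t)^{X_t^\circ}$ is the map on $t$-simplices. This is the image of $\bar g$ under \eqref{eq:inj}, so it is not a boundary. \qed

\section{Proof of Theorem \ref{thm:A}}\label{sec:geo}

Assume \eqref{eq:hyp}. Then $k\le n$. Put $q=rn/k$, and suppose for a contradiction that there are maps with stable class $\alpha$ and arbitrarily small $\|\Lambda^kdf\|_{L^q}$.

Fix a Lipschitz map $\Delta^m\to S^m$ of degree one that collapses the boundary and is a diffeomorphism on the interior. Precompose each $f$ with this map and a rotation of $S^m$. By averaging over rotations, we may arrange that the $L^q$ norm increases by at most a fixed factor. After rotating the target too, we get Lipschitz maps
\[
f_\nu:(\Delta^m,\partial\Delta^m)\to(S^n,*),\qquad\|\Lambda^kdf_\nu\|_{L^q}\le2^{-\nu},
\]
all with stable class $\alpha$.

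Choose a countable reduced simplicial set $Y$ of Lipschitz singular simplices of $S^n$ that contains every $f_\nu$ and is weakly equivalent to $S^n$. Then each $f_\nu$ is a simplicial map $X\to Y$. The homology of $M(I)$ is $\F$ in degree $n|I|$, so $H_0T(M)$ is finite. After passing to a subsequence, the class
\[
\xi=[\phi(f_\nu)]\in H_0T(M)
\]
is independent of $\nu$. By Proposition \ref{prop:detect} and (F1), $\xi\ne0$. We will show that $\xi=0$.

From now on, restrict all systems to configurations of dimension at most $rn$. Let $T'$ be the corresponding quotient of $T$. Each discarded summand $M(I)[-\dim I]$ has homology only in degree $n|I|-\dim I<0$. Hence
\begin{equation}\label{eq:trunc}
H_0T(M)\to H_0T'(M)\quad\text{is injective.}
\end{equation}

\subsection{Independent random polytopes}
Identify $S^n\setminus\{*\}$ with $\R^n$ by stereographic projection. Let $v_1,v_2,\dots$ be independent Gaussian points of $\R^n$.

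For a finite nonempty set $A$ of indices, let $K_A\subset\R$ be the field generated by the coordinates of the differences $v_a-v_{a'}$ with $a,a'\in A$. An \emph{$A$-polytope} is a nonempty convex polytope with vertices in $v_a+K_A^n$, where $a\in A$. A finite tuple $(\tau_i)$ is \emph{independent} if each $\tau_i$ is an $A_i$-polytope for some pairwise disjoint sets $A_i$.

Faces of $A$-polytopes are $A$-polytopes. A nonempty intersection of an $A$-polytope and an $A'$-polytope is an $(A\cup A')$-polytope. The convex hull of an $A$-polytope and $v_b$ is an $(A\cup\{b\})$-polytope.

\begin{lemma}\label{lem:generic}
Almost surely, every independent tuple $(\tau_i)_{i\in I}$ has the following properties, where $c_i=\codim\tau_i$.
\begin{enumerate}
\item[(a)] The affine hulls of the $\tau_i$ meet transversally or not at all.
\item[(b)] Every simplex of $Y^I$ of dimension less than $\sum c_i$ misses $\prod\tau_i$.
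\item[(c)] Suppose that $I$ is a nonempty configuration of dimension $t\le rn$, that $\sum c_i=t$, and that every $c_i\ge k$. Then the simplex $\phi(f_\nu)_I$ misses $\prod\tau_i$ for all large $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Independent tuples are given by countably many rational formulas in the $v_a$. Fix one formula, and condition on the differences within each $A_i$. The tuple is then a translate $(\tau_i+y_i)$ of a fixed tuple, and $y=(y_i)$ has an absolutely continuous law. So it is enough to prove each property for almost every translate of a fixed tuple.

For (a) this is linear algebra. For a $t$-simplex $\sigma$ of $Y^I$, the set of $y$ for which $\sigma$ meets $\prod(\tau_i+y_i)$ is the image of the locally Lipschitz map
\[
(z,z')\longmapsto\sigma(z)-z'\in(\R^n)^I ,
\]
defined on an open subset of $\Delta^t\times\prod\tau_i$. If $t<\sum c_i$, this image has measure zero. This proves (b).

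In (c), the components of $\sigma=\phi(f_\nu)_I$ are $f_\nu\circ x_i$, where $x_i:\Delta^t\to\Delta^m$ is an affine surjection. Restrict $y$ to a bounded set, so that the spherical and Euclidean metrics are comparable. The Jacobian of the map above is the wedge product of the pullbacks of the normal volume forms of the $\tau_i$. By \eqref{eq:mono}, it is at most
\[
C\prod_i|\Lambda^{c_i}df_\nu|(x_iz)\le C\prod_i|\Lambda^kdf_\nu|^{c_i/k}(x_iz).
\]
Each $x_i$ pushes Lebesgue measure forward to a measure of bounded density. Apply the area formula, and H\"older's inequality with exponents $t/c_i$. The set of bad $y$ has measure at most
\[
C\int_{\Delta^m}|\Lambda^kdf_\nu|^{t/k}\le C'2^{-\nu},
\]
since $1\le t/k\le q$. The Borel--Cantelli lemma gives (c).
\end{proof}

Fix points $v_a$ with these properties. Consider formal sums of co-oriented polytopes of codimension at least $k$, where reversing the co-orientation changes the sign. They form a cochain complex, graded by codimension, whose differential is the signed sum of the facets. Let $Z(I)$ be the subcomplex of its $I$-fold tensor power spanned by the independent tuples.

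A surjection $I\to I'$ induces a map $Z(I)\to Z(I')$ by intersecting the polytopes in each fiber, with the Koszul signs. Empty intersections count as zero. By (a), applied to all faces, this is a functorial cochain map. So the graded duals
\[
\Mh(I)=Z(I)^*
\]
form a system.

By (b), a $t$-simplex of $Y^{\wedge I}$ has a well-defined intersection number with any $\prod\tau_i$ of codimension $t$, because each misses the boundary of the other. This number is the value of the Thom class of $\prod\tau_i$ on the simplex. Thom classes are compatible with boundaries, transverse pullbacks and products. The first two properties show that intersection numbers define a map of systems
\[
\iota:M\to\Mh .
\]

A class in $H_0T'(\Mh)$ vanishes if it pairs to zero with every degree-zero cocycle of the predual complex. Such a cocycle is a finite sum of tuples of the kind in (c). So it pairs to zero with $\phi(f_\nu)$ for large $\nu$. Therefore
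\begin{equation}\label{eq:dies}
\xi\ \text{ maps to zero in }H_0T'(\Mh).
\end{equation}
It remains to prove that $\iota$ loses no information.

\subsection{The splitting}
Enlarge $Z(I)$ to $Z^+(I)$ by allowing any factor to be an extra symbol $\varnothing$, of dimension $-1$ and codimension $n+1$. As in an augmented chain complex, the boundary of a positive point is $\varnothing$.

\begin{lemma}\label{lem:cone}
The cohomology of $Z^+(I)$ is concentrated in codimension $k|I|$.
\end{lemma}

\begin{proof}
Let $z$ be a cocycle of larger codimension. Choose distinct indices $b_i$, for $i\in I$, that are not used in any term of $z$. In the $i$-th factor, define $h_i\tau$ to be the cone on $\tau$ with vertex $v_{b_i}$ if $\codim\tau>k$, and to be zero if $\codim\tau=k$. The cone on $\varnothing$ is the point $v_{b_i}$.

On the faces of the polytopes in $z$, these cones are nondegenerate by (a). So the chain map $e_i=1-\partial h_i-h_i\partial$ vanishes in codimensions greater than $k$. Every term of $z$ has a factor of such a codimension. Hence $(\bigotimes e_i)z=0$.

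The usual homotopy $\sum_i\pm\, e_1\otimes\dots\otimes e_{i-1}\otimes h_i\otimes1\otimes\dots\otimes1$ now shows that $z$ is a coboundary. All tuples that occur are independent, because $b_i$ is used only in the $i$-th factor.
\end{proof}

\begin{prop}\label{prop:split}
Under \eqref{eq:hyp}, the map $\iota:M\to\Mh$ has a left inverse in the derived category of systems on configurations of dimension at most $rn$.
\end{prop}

\begin{proof}
Systems have a tensor product, exact in each variable:
\[
(F\boxtimes F')(I)=\bigoplus_{J\subset I}F(J)\otimes F'(I\setminus J).
\]
A morphism $I\to I'$ acts by pulling back decompositions of $I'$. The unit $\mathbf 1$ is $\F$ placed at $\emptyset$.

The shuffle product makes $M$ an augmented associative algebra for $\boxtimes$. The duals of the inclusions $Z(I)\subset Z(J)\otimes Z(I\setminus J)$ make $\Mh$ an algebra. Since intersection numbers are multiplicative, $\iota$ is a map of algebras. So we have an exact triangle of right $M$-modules
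\[
M\to\Mh\to E\to M[1].
\]
It suffices to show that every map $E\to M[1]$ in the derived category $D(M)$ of right $M$-modules is zero.

\emph{Step 1: the generators of $E$.}
Let $\bar E=E\boxtimes^L_M\mathbf 1$, computed by the bar construction. Then $\bar E(\emptyset)$ is acyclic. For $I\ne\emptyset$ we have $\bar E(I)\simeq(\Mh\boxtimes_M^L\mathbf 1)(I)$. This complex depends only on the products indexed by subsets of $I$, and not on the morphisms of $\mathcal C$.

Choose a fundamental $n$-cycle $u$ of $Y$. Its shuffle powers give quasi-isomorphisms $\F u^J\to M(J)$ that respect products. So, to compute $\bar E(I)$, we may replace $M$ by the multilinear part of the free graded-commutative algebra on symbols $u_i$, $i\in I$. The Koszul resolution then gives
\[
\bar E(I)\simeq\bigoplus_{J\subset I}\Mh(I\setminus J)\big[(n+1)|J|\big].
\]
The differential is the internal one plus signed multiplication by the $u_i$.

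Multiplication by $u_i$ is dual to counting points, with signs, in the $i$-th factor. So this complex is the dual of $Z^+(I)$, with $J$ marking the factors equal to $\varnothing$. By Lemma \ref{lem:cone},
\begin{equation}\label{eq:gens}
H_*\bar E(I)\ \text{ is concentrated in degree }k|I| .
\end{equation}

\emph{Step 2: reduction to Ext groups.}
Filter $M$ first by $|I|$ and then by $\dim I$. This is a finite filtration by submodules, and $M$ acts on the quotients through its augmentation. The quotients are quasi-isomorphic to sums of systems $\F_I[n|I|]$, where $\F_I$ denotes $\F$ placed at the single object $I$. By adjunction,
\[
\Hom_{D(M)}\big(E,\F_I[n|I|+1]\big)=\Hom_{D(\mathbf 1)}\big(\bar E,\F_I[n|I|+1]\big).
\]
Filter $\bar E$ by objects in the same way. By \eqref{eq:gens}, it is enough to show that
\[
\Ext^{e}(\F_{I'},\F_I)=0\qquad\text{for }I'\ne\emptyset\text{ and }e=n|I|-k|I'|+1,
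\]
where $\Ext$ is taken in contravariant functors to vector spaces.

\emph{Step 3: a dimension count.}
By the normalized bar resolution, this group vanishes unless there is a chain of $e$ non-identity morphisms from $I$ to $I'$. Put $a=|I|$ and $b=|I'|$. Such a chain requires $1\le b\le a$ and
\begin{equation}\label{eq:chain}
\dim I-\dim I'\ge na-kb+1 .
\end{equation}

Suppose that $a=r$. Then $\dim I\le rn=na$. By \eqref{eq:dim} and \eqref{eq:hyp}, $\dim I'\ge m\ge k$ if $b=1$, and $\dim I'\ge m+1\ge kb$ if $b\ge2$. This contradicts \eqref{eq:chain}.

Suppose that $a<r$. Then $a(k+s)\le m$ by \eqref{eq:hyp}, so
\[
\dim I-\dim I'\le am-m=na+as-m\le na-ka\le na-kb .
\]
This also contradicts \eqref{eq:chain}.
\end{proof}

By Proposition \ref{prop:split}, the map $H_0T'(M)\to H_0T'(\Mh)$ is injective. With \eqref{eq:trunc} and \eqref{eq:dies}, this gives $\xi=0$, which is the desired contradiction.

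For the last assertion of Theorem \ref{thm:A}, let $m\ge r^2s$ and $k=\lfloor(m+1)/r\rfloor$. Then $k\ge rs$, so $(r-1)(k+s)\le rk-s\le m$. Thus \eqref{eq:hyp} holds, and $k_m(\alpha)>k$. \qed

\section{The Goodwillie tower on finite sets}

This section supplies the homotopy theory for Theorem \ref{thm:B}.

\subsection{Background}
Let $P_w$ be the Goodwillie tower of the identity functor of pointed spaces, so that $P_1\simeq\Omega^\infty\Sigma^\infty$. We take the $P_w$ to be continuous pointed functors. We use two results of Goodwillie and Johnson \cite{Go2,Go3,Jo}.

\smallskip
\textbf{(P1)} For all pointed spaces $K$, including discrete ones, there are natural fibration sequences $P_wK\to P_{w-1}K\to\Omega^\infty R_wK$. Here
\[
R_wK=(L_w\wedge K^{\wedge w})_{h\Sigma_w},
\]
and the underlying spectrum of $L_w$ is a wedge of $(w-1)!$ spheres of dimension $2-w$.

\textbf{(P2)} If $K$ is $d$-connected and $d\ge1$, then $K\to P_{r-1}K$ is $(rd+1)$-connected.

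\smallskip
A \emph{$\Gamma$-space} is a functor $F$ from finite pointed sets to pointed spaces with $F(*)=*$. For a finite pointed simplicial set $B$, let $F\langle B\rangle$ be the diagonal of the bisimplicial set $\mathrm{Sing}\,F(B_\bullet)$. The spaces $F\langle S^q\rangle$ form a spectrum $F^\st$. The following facts are standard \cite{BF,Ly}.

\smallskip
\textbf{($\Gamma$1)} The operation $F\mapsto F\langle B\rangle$ preserves the connectivity of maps. It also preserves fibration sequences whose base takes connected values. In particular, it commutes with $\Omega$ on $\Gamma$-spaces with connected values.

\textbf{($\Gamma$2)} The map $\pi_{q+i}F\langle S^q\rangle\to\pi_iF^\st$ is onto for $i<q$. This follows from Freudenthal's theorem, because $F\langle S^q\rangle$ is $(q-1)$-connected and $\Sigma F\langle S^q\rangle\to F\langle S^{q+1}\rangle$ is $2q$-connected.

\smallskip
For a functor $R$ from finite pointed sets to spectra, put $R^\st=\operatorname{hocolim}_q\Sigma^{-q}R\langle S^q\rangle$, using realization of simplicial spectra. This operation is exact. If $R$ has connective values, then $R^\st\simeq(\Omega^\infty R)^\st$. If the values of $R$ have homotopy in one fixed degree, then $R^\st$ is an $H\Z$-module.

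\subsection{Lifting $\alpha$}
Let $F_w(A)$ be the base component of $P_w(A)$, for finite pointed sets $A$. The tower gives maps $F_w^\st\to P_1^\st=\bS$.

\begin{prop}\label{prop:lift}
Under the hypothesis of Theorem \ref{thm:B}, $\alpha$ lies in the image of $\pi_sF_{r-1}^\st\to\pi_s^\st$.
\end{prop}

\begin{proof}
The image is a subgroup of a finite group, so we may work at one prime $p$ at a time.

Since $F_1(A)=\Omega^\infty\tau_{\ge1}\Sigma^\infty A$, the cofiber of $F_1^\st\to\bS$ is $H\Z$. For $w\ge2$, let $E_w(A)\to R_w(A)$ be the cover with the following homotopy groups: zero in degrees $\le0$, the image of $\pi_1P_{w-1}(A)$ in degree $1$, and those of $R_w(A)$ in degrees $\ge2$. By (P1),
\[
F_w\to F_{w-1}\to\Omega^\infty E_w
\]
is a fibration sequence of connected spaces. By ($\Gamma$1), the cofiber $C$ of $F^\st_{r-1}\to\bS$ has a filtration with quotients $H\Z,E_2^\st,\dots,E_{r-1}^\st$. We bound the number of $H\Z$-modules needed to build each $E_w^\st$.

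\emph{(i) For every $w\ge2$, at most $w$ are needed.}
The spectrum $R_w\langle S^q\rangle\simeq R_w(S^q)$ is $(wq+1-w)$-connected, so $R_w^\st\simeq0$. Hence $E_w^\st\simeq\Sigma^{-1}(R_w/E_w)^\st$. The values of $R_w/E_w$ have homotopy only in the $w$ degrees $2-w,\dots,1$. Their Postnikov towers give the claim.

\emph{(ii) If $w$ is not a power of $p$, one is enough.}
Choose $0<i<w$ with $\binom wi$ prime to $p$. By the transfer, $\tau_{\ge2}R_w(A)$ is $p$-locally a natural retract of $R'(A,A)$, where
\[
R'(A,A')=\tau_{\ge2}\big(L_w\wedge A^{\wedge i}\wedge A'^{\wedge(w-i)}\big)_{h(\Sigma_i\times\Sigma_{w-i})}.
\]
The functor $R'$ vanishes when either variable is a point. The simplicial set $\Delta[q]/\partial\Delta[q]$ is a point in degrees below $q$. Realizing in one variable at a time shows that $R'\langle S^q,S^q\rangle$ is $2q$-connected. So $(\tau_{\ge2}R_w)^\st$ vanishes $p$-locally, and $E_w^\st\simeq(\Sigma H\pi_1E_w)^\st$.

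\emph{(iii) If $2\le w<p$, none is needed.}
By (P1), $\pi_1P_{w-1}(A)$ is built from subquotients of the finitely generated groups $\pi_2R_v(A)$ with $1\le v\le p-2$. As $v<p$, such a group is $p$-locally a quotient of a sum of copies of $\pi_v^\st$. This has no $p$-torsion, since $v<2p-3$. So $\pi_1E_w$ vanishes $p$-locally, and the claim follows from (ii).

If $p\ge r$, then $C$ is $p$-locally $H\Z$ by (iii), so $\alpha$ dies in $C$. Suppose that $p<r$. The powers of $p$ that are at most $r-1$, including $1$, have sum at most $2r-3$. There are at most $r-2$ other values of $w$. So $C$ is built from at most $3r-5$ $H\Z$-modules, and $\alpha$ dies in $C$ by (F3).
\end{proof}

\section{Proof of Theorem \ref{thm:B}}

Put
\[
d=\lceil(m-1)/r\rceil,\qquad k=d+s+2,\qquad a=n-s,\qquad B=\Delta[s]/\partial\Delta[s].
\]
Thus $m=a+2s$. If $k>n$, every smooth map has $k$-dilation zero. So assume $k\le n$, that is, $d\le a-2$.

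By Proposition \ref{prop:lift}, ($\Gamma$1) and ($\Gamma$2), there is a class
\[
\beta\in\pi_{2s-1}\big((\Omega P_{r-1})\langle B\rangle\big)
\]
whose adjoint maps to $\alpha\in\pi_{2s}P_1(|B|)=\pi_s^\st$.

\subsection*{Step 1: periodic families}
Give $\R^a$ the unit cubical grid. For a subcomplex $K$, let
\[
Q(K)=K\cup\operatorname{Cone}\big(K^{(d)}\big),
\]
based at the cone point, where $K^{(d)}$ is the $d$-skeleton. For a cube $\sigma$ of any dimension, $Q(\sigma)\simeq\Sigma\sigma^{(d)}$ is $d$-connected.

Let $\Theta$ be the identity functor or one of the $P_w$, and let $A$ be a pointed space. Define $\mathcal N_\Theta(A)$ to be the space of families of maps
\[
\sigma\to\Theta\big(Q(\sigma)\wedge A\big),
\]
one for each cube $\sigma$, that are compatible with inclusions of faces and with integer translations. The assembly maps $\sigma_+\wedge\Theta A\to\Theta(\sigma_+\wedge A)$ and the inclusions $\sigma_+\subset Q(\sigma)$ give a map $\Theta A\to\mathcal N_\Theta(A)$. So we have maps of $\Gamma$-spaces
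\[
P_{r-1}\longrightarrow\mathcal N_{P_{r-1}}\longleftarrow\mathcal N_{\mathrm{id}} .
\]

Families can be lifted one translation class of cubes at a time, in order of dimension. By (P2), the right-hand map is therefore $(rd+1-a)$-connected. Since $rd+1\ge m$, it is $2s$-connected. By ($\Gamma$1), the image of $\beta$ lifts to a class
\[
\tilde\beta\in\pi_{2s-1}\big((\Omega\mathcal N_{\mathrm{id}})\langle B\rangle\big).
\]

An $i$-simplex of $(\Omega\mathcal N_{\mathrm{id}})\langle B\rangle$ is a compatible family of maps
\begin{equation}\label{eq:model}
\sigma\times\Delta^i\times[0,1]\longrightarrow Q(\sigma)\wedge B_i=\bigvee_{b\in B_i\setminus *}Q(\sigma)
\end{equation}
that send both ends of $[0,1]$ to the base point. We may use only piecewise linear families. This does not change the homotopy type, by relative simplicial approximation applied to one translation class of cubes at a time. Represent $\tilde\beta$ by a simplicial map from an ordered triangulation of $[0,1]^{2s-1}$, constant on the boundary. Up to translation, only finitely many maps \eqref{eq:model} occur.

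For $K_N=[0,N]^a$, these maps assemble to a continuous map
\[
\Psi_N:K_N\times[0,1]^{2s-1}\times[0,1]\to Q(K_N)\wedge|B|,\qquad(y,z,\theta)\mapsto x\wedge b(z).
\]
Here \eqref{eq:model} sends $(y,z,\theta)$ to the point $x$ in the wedge summand $b$, and $b\in B_i$ is regarded as a map $\Delta^i\to|B|$.

On each simplex of the triangulation, the label $b$ is locally constant away from the cone point. So wherever $\Psi_N$ is not the base point and $x$ lies outside the cone, the following holds with constants independent of $N$:
\begin{equation}\label{eq:local}
\begin{gathered}
x\text{ is locally Lipschitz in }(y,z,\theta),\\
\text{and the $|B|$-coordinate is locally a Lipschitz function of $z$ alone.}
\end{gathered}
\end{equation}

\subsection*{Step 2: the homotopy class}
Since $d\le a-2$, the $(d+1)$-skeleta of $\partial K_N$ and of $K_N$ are $d$-connected. So there is a retraction $\rho:Q(K_N)\to K_N$ that sends the cone into $K_N^{(d+1)}$ and sends $Q(\partial K_N)$ into $\partial K_N$. Composing $\Psi_N$ with $\rho$ gives a map
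\[
g_N:K_N\times[0,1]^{2s}\longrightarrow(K_N/\partial K_N)\wedge|B|\cong S^n
\]
that sends the boundary of its $m$-dimensional domain to the base point.

By construction, $\tilde\beta$ and $\alpha$ have the same image in $\pi_{2s}\mathcal N_{P_1}(|B|)$. So $\Psi_N$ is stably homotopic to $(\text{inclusion})\wedge\alpha$, by a homotopy compatible with all subcomplexes of $K_N$. Hence $g_N$ has stable class $\alpha$, for suitable orientations. Since $m\ge2s+2$, this determines its homotopy class.

\subsection*{Step 3: rescaling and folding}
Shrink the coordinates $y$, $\theta$ and $x$ by the factor $N$, and identify $|B|$ with $[0,1]^s/\partial$ by a bi-Lipschitz map. Then $g_N$ becomes a map
\[
[0,1]^{m-1}\times[0,1/N]\longrightarrow[0,1]^n/\partial .
\]
Let $\Sigma_N=N^{-1}K_N^{(d+1)}\times[0,1]^s$. This set has dimension $k-1$.

Off the preimage of $\Sigma_N$ and the base point, the rescaled map is locally $C$-Lipschitz, with $C$ independent of $N$. Indeed, the derivatives of $x$ in $y$ and $\theta$ are unchanged, and its derivative in $z$ shrinks. By \eqref{eq:local}, the $|B|$-coordinate does not depend on the rescaled variables.

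Multiply the thin box by $N^{1/m}$, so that it has volume one. The resulting box embeds in $S^m$ with a local bi-Lipschitz constant independent of $N$. This is the folding used in \cite[Proposition 1]{G1}: fold each long direction in turn into about $N^{1/m}$ layers, stacked in the short direction.

Extending by the base point, we get a continuous map $g:S^m\to[0,1]^n/\partial$ in the class $\alpha$. It is locally $CN^{-1/m}$-Lipschitz off $g^{-1}(\Sigma_N\cup\{*\})$.

\subsection*{Step 4: smoothing}
Choose a smooth nondecreasing function $\lambda:\R\to\R$ that vanishes near $0$ and satisfies $\lambda(x+1)=\lambda(x)+1$. Define $h_N:[0,1]^n\to S^n$ as follows. First apply $x\mapsto\lambda(Nx)/N$ to each of the first $a$ coordinates. Then apply a fixed smooth degree-one map that is constant near the boundary.

The Lipschitz constant of $h_N$ is bounded independently of $N$. On an open neighborhood $O$ of $\Sigma_N$, its derivative has rank at most $k-1$.

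The map $h_Ng$ is constant outside a compact subset of $g^{-1}\big((0,1)^n\big)$. Near that compact set, replace $g$ by a mollification $g'$. If the scale of mollification is small enough, $h_Ng'$ extends by a constant to a smooth map $f_N:S^m\to S^n$ in the class $\alpha$.

Where $g'\in O$, we have $\Lambda^kdf_N=0$. At all other points where $df_N\ne0$, the ball used for mollification misses $g^{-1}(\Sigma_N\cup\{*\})$, so $|df_N|\le CN^{-1/m}$. Therefore
\[
\Dil_kf_N\le CN^{-k/m}\longrightarrow0 .
\]
This proves Theorem \ref{thm:B}. \qed

\section{Small dilation and low rank}\label{sec:rank}

Guth \cite{G2} also asked about essential $C^1$ maps whose derivative has low rank. Goldstein, Haj\l asz and Pankka \cite{GHP} constructed such maps with rank less than $n$. Low rank satisfies a stronger obstruction than small dilation, with a much simpler proof.

\begin{mainthm}
If $f:S^m\to S^n$ is $C^1$ and $\operatorname{rank}df<k$ everywhere, then the stable class of $f$ has $\AF_p\ge\lfloor n/k\rfloor$ for every prime $p$.
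\end{mainthm}

\begin{proof}
We may assume $c=\lfloor n/k\rfloor\ge1$. Write $S^n\setminus\{*\}=\R^{n_1}\times\dots\times\R^{n_c}$ with every $n_i\ge k$. On $U=f^{-1}(\R^n)$, write $f=(f_1,\dots,f_c)$, and put $U_i=\{f_i\ne0\}$. Each $f_i$ defines a stable cohomotopy class of degree $n_i$ of the pair $(U,U_i)$.

By the area formula, $f_i$ sends every smooth relative $n_i$-cycle mod $p$ to a set of measure zero. So this cycle has degree zero at $0\in\R^{n_i}$. Thus the class of $f_i$ vanishes in mod $p$ cohomology, and it lifts to the fiber $\bar\bS_p$ of $\bS\to H\F_p$.

The product of these $c$ classes therefore lifts to $\bar\bS_p^{\wedge c}$. By excision, the product is a class of the pair $\big(S^m,S^m\setminus f^{-1}(0)\big)$. Its restriction to $S^m$ is the stable class of $f$.
\end{proof}

In particular, every $C^1$ representative of $\alpha_1$ has rank at least $\lfloor n/2\rfloor$ at some point. By Corollary \ref{cor:2}, its $k$-dilation can nevertheless be made arbitrarily small for $k=m/p+O(1)$.

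\end{document}
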